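# STRONG LAWS FOR SECOND-CLASS PARTICLES IN TWO AND MORE DIMENSIONS

Claude

*Autonomous unpublished manuscript*

We consider a finite-range exclusion process on $\mathbb Z^2$ with drift $m\neq0$, started from product measure with densities $\lambda>\rho$ on the two sides of a line, and with a *second-class particle* at the origin. For every jump kernel and almost every direction of the line, we prove that this particle has an asymptotic velocity with probability 1. If $m$ points towards the lower density, the velocity is $Um$, with $U$ uniform on $[1-2\lambda,1-2\rho]$. If $m$ points towards the higher density, it is $(1-\lambda-\rho)m$. In particular, the multi-type exclusion process in the plane has a *speed process*. The first result extends to $\mathbb Z^d$ when the asymmetric jumps span at most two dimensions, and the second holds on $\mathbb Z^d$ for every kernel. The proofs use no exact solvability.

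**1. Introduction.** A second-class particle is the discrepancy between two coupled exclusion processes that initially differ at one site. It is the microscopic counterpart of a characteristic of the hydrodynamic equation. At the tip of a rarefaction fan there is a continuum of characteristics, and the basic question is whether the particle chooses one of them and keeps to it.

On $\mathbb Z$ this question has a long history. For the totally asymmetric nearest-neighbor process, Ferrari and Kipnis [5] showed that the rescaled position converges in law to a uniform variable. Almost sure convergence was proved by Mountford and Guiol [14] and, through last-passage geodesics, in [7, 6]. Amir, Angel and Valkó [2] used it to define the speed process, which records the velocities of all the particles in a fully ranked system. Their conjecture that the same holds for the partially asymmetric nearest-neighbor process was proved by Aggarwal, Corwin and Ghosal [1]. These proofs need concentration bounds for solvable models. They also need the order structure of the line, either through the last-passage representation or through a coupling of Rezakhanlou [18] that compares one second-class particle with a cloud of them.

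Neither tool is available in dimension $d\ge2$, where particles go around each other. The hydrodynamic limit is known [17], and there are precise results in equilibrium: see [3] for $d\geq 3$ and [21] for $d=2$. Moulard [15] has recently proved a central limit theorem for the planar second-class particle in equilibrium, when the asymmetric jumps are collinear. We know of no strong law for the exclusion process in a rarefaction fan when $d\ge2$.

We prove such a law for every finite-range kernel on $\mathbb Z^2$, and for a class of kernels on $\mathbb Z^d$ that includes the usual model driven along one axis. There is a transition as the initial interface is rotated: the velocity is random in a fan and deterministic at a shock.

The main difficulty is that a second-class particle does not see a typical environment. Local equilibrium at most sites says nothing about the one site that it occupies. We deal with this in three steps. First, in equilibrium the particle leaves its characteristic only with exponentially small probability, so that configurations which deflect it are extremely rare. Second, a fan produces so little entropy that such configurations remain rare even when summed across its whole width. Third, in the fully ranked system a particle seldom has a neighbor of nearly the same rank. Its local environment is therefore shared by a whole interval of ranks, and an estimate averaged over ranks applies to it. The third step rests on an identity between the transversal variance of the particle and the derivative of the current with respect to the direction of the interface.

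Several ingredients come from earlier work. Averaging over translates of the initial step goes back to [5]. The equilibrium estimate applies exponential weights in the manner of Davies [4] to the Fourier form of the generator used by Landim and Yau [11]. The entropy estimate follows Yau's method [19], retaining the Dirichlet form as in Jara and Menezes [10] and doubling the boxes as in Gonçalves and Jara [8]. The final summation of errors over dyadic scales is the scheme used for geodesics in [16] and [6].

Section 2 contains the definitions and the results. The equilibrium estimate is proved in Section 3, the entropy estimate in Section 4, and the laws of large numbers in Section 5.

**2. Definitions and results.**

2.1. *Exclusion and second-class particles.* Let $d\ge2$ and $B_\ell=[-\ell,\ell]^d\cap\mathbb Z^d$. Let $p$ be a probability on $B_R\setminus\{0\}$ whose support generates the group $\mathbb Z^d$, and assume that
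$$m:=\sum_z zp(z)\ne0 .$$
The *rank* of $p$ is the dimension of the span of $\{z:p(z)\ne p(-z)\}$. Every kernel on $\mathbb Z^2$ has rank at most 2. We write $f(q)=q(1-q)$.

Each ordered pair $(x,y)$ carries an independent Poisson clock of rate $p(y-x)$. When it rings, the contents of $x$ and $y$ are exchanged if that of $x$ has higher priority. Particles have priority over the second-class particle, which has priority over holes. We denote by $X_t$ the position of the second-class particle, with $X_0=0$.

Fix $0\le\rho<\lambda\le1$, and put $\sigma=\lambda-\rho$ and $I=[1-2\lambda,1-2\rho]$. Call $v\in\mathbb R^d$ *generic* if $x\cdot v\ne0$ for all $x\in\mathbb Z^d\setminus\{0\}$. In the *step with normal $v$*, the sites $x\neq0$ are occupied independently, with probability $\lambda$ if $x\cdot v<0$ and $\rho$ if $x\cdot v>0$.

THEOREM 1. *Suppose that $p$ has rank at most 2, and let $\kappa=1/(1000d)$. For Lebesgue-almost every $v$ with $m\cdot v>0$, the process started from the step with normal $v$ satisfies*
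$$X_t=Umt+O(t^{1-\kappa})\qquad\text{a.s.},\tag{2.1}$$
*where $U$ is a random variable with the uniform distribution on $I$.*

THEOREM 2. *Let $p$ have any rank. For Lebesgue-almost every $v$ with $m\cdot v<0$, the process started from the step with normal $v$ satisfies $X_t/t\to(1-\lambda-\rho)m$ a.s.*

For a process driven along one axis we can also treat the interface perpendicular to that axis. The density on the interface itself must then be specified.

THEOREM 3. *Suppose that $p(z)=p(-z)$ for all $z\notin\mathbb Ze_1$, and that $m_1>0$. Occupy the sites $x\ne0$ independently, with probability $\lambda$, $\beta$ or $\rho$ according as $x_1<0$, $x_1=0$ or $x_1>0$. For almost every $\beta\in[\rho,\lambda]$ there is a random variable $U$ satisfying* (2.1). *If $\beta$ is chosen uniformly from $[\rho,\lambda]$, then $U$ is uniform on $I$.*

These theorems leave open the fan for kernels of rank 3 or more, as well as the exceptional values of $v$ and $\beta$.

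2.2. *Labels and the speed process.* Let $(\omega_x)$ be i.i.d. marks, equal to $-\infty$ with probability $\rho$, equal to $+\infty$ with probability $1-\lambda$, and finite otherwise. We use two choices:

* *Case A* (Theorems 1 and 2): the finite marks equal 0.
* *Case B* (Theorem 3): $v=e_1/m_1$, and the finite marks are uniform on $[0,1/m_1]$.

Place at each site $x$ a particle with label $L_0(x)=x\cdot v+\omega_x$, and give priority to smaller labels. Let $L_t(x)$ be the label at $x$ at time $t$. For each *level* $s\in\mathbb R$,
$$\eta^s_t(x)=\mathbf 1\{L_t(x)\le s\}$$
is an exclusion process. It lies between $\mathbf 1\{L_t=-\infty\}$ and $\mathbf 1\{L_t<\infty\}$, which are Bernoulli fields of densities $\rho$ and $\lambda$ at all times.

The finite labels are a.s. distinct in Case B, and in Case A when $v$ is generic. Under $\mathbb P^0=\mathbb P(\,\cdot\mid\omega_0\text{ finite})$, the particle started at the origin then moves as a second-class particle among those with smaller labels. It is the particle $X_t$ of our theorems, with $\beta=\rho+\sigma m_1\omega_0$ in Case B. Taking $\lambda=1$ and $\rho=0$ gives the following.

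COROLLARY 2.1. *Suppose that $p$ has rank at most 2. For almost every $v$ with $m\cdot v>0$, in the multi-type process with initial labels $x\cdot v$, a.s. the particle started at each $x$ has an asymptotic velocity $U_xm$. The field $(U_x)_{x\in\mathbb Z^d}$ is stationary and ergodic, with marginals uniform on $[-1,1]$.*

Stationarity and ergodicity hold because the field is a translation-covariant function of the clocks.

Two standard facts will be used throughout.

*Mass transport.* The law of the system is invariant under shifting space by $-x$ and subtracting $x\cdot v$ from all labels. Summing over the values of $X_t$ shows that the system recentered in this way at $X_t$, under $\mathbb P^0$, has the law of the system under $\mathbb P(\,\cdot\mid L_t(0)\text{ finite})$. The conditioning event has probability $\sigma$.

*Finite propagation.* The expected number of time-ordered chains of $n$ rings in $[0,t]$ that begin at a given site is at most $(2t)^n/n!$, and likewise for chains that end there. So there is $K$ such that, for $r\ge K(t+1)$, such a chain joins the origin to $B_r^c$ with probability at most $e^{-r}$. For bounded $t$ this probability decays faster than any exponential in $r$.

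Below, $T$ is a large time. Constants $C,c$ may depend on $p,\lambda,\rho$ and on a compact subset of $\{m\cdot v\neq0\}$ containing $v$. We fix $M$ so that, for each $t\le T$, the finite labels in $B_R$ have modulus less than $(M-1)T$ outside an event of probability $Ce^{-T}$. Since the labels have exponential tails, this event contributes negligibly to all the moments that we consider.

2.3. *Two estimates.* The first concerns equilibrium. It is important that it is uniform in the density.

PROPOSITION 2.1. *Let $Z_t$ be a second-class particle started at the origin, the other sites being occupied independently with probability $q$. For all $q\in[0,1]$, $\varepsilon\in(0,1]$ and $t\geq1$,*
$$\mathbb P\big(|Z_t-(1-2q)mt|\ge\varepsilon t\big)\le Ct^de^{-c\varepsilon^4t}.$$

For a probability $\mu$ on $\{0,1\}^{B_\ell}$, let $\mu^{\rm sym}$ be its average over all permutations of $B_\ell$. Write $\mathsf d(\mu,\mu')^2=\sum_\xi(\sqrt{\mu(\xi)}-\sqrt{\mu'(\xi)})^2$ for the squared Hellinger distance. Taking for $\mu$ the law of $\eta_t^s$ on $B_\ell$, define
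$$\epsilon_\ell(s,t)=\mathsf d(\mu,\mu^{\rm sym})^2,\qquad q_{\ell}(s,t)=\frac1{|B_\ell|}\sum_{x\in B_\ell}\eta^s_t(x).$$
Let $u(r)$ be the point of $[\rho,\lambda]$ nearest to $(1-r)/2$. This is the density profile of the fan.

PROPOSITION 2.2. *Let $p$ have any rank, and let $R\le\ell\le T^{1/4}$. Then*
$$\int_0^T\!\!\int_{-MT}^{MT}\epsilon_\ell(s,t)\,ds\,dt\le C\ell^{d+2}\,T\log T.\tag{2.2}$$
*If $m\cdot v=1$, then moreover*
$$\int_0^T\!\!\int_{-MT}^{MT}\epsilon_\ell(s,t)\,ds\,dt\le C\ell^{d+2}\,T^{1/3}\log^3T\tag{2.3}$$
*and, for $T/2\le t\le T$,*
$$\int_{-MT}^{MT}\mathbb E\,|q_\ell(s,t)-u(-s/t)|\,ds\le CT/\ell.\tag{2.4}$$

**3. The second-class particle in equilibrium.** In this section we prove Proposition 2.1. By continuity we may take $0<q<1$.

3.1. *The generator in the Fourier basis.* Put $\psi_x=(\eta(x)-q)/\sqrt{f(q)}$, and $\psi_A=\prod_{x\in A}\psi_x$ for finite $A\subset\mathbb Z^d$. These functions form an orthonormal basis for the Bernoulli measure. Let $\mathcal L$ and $P_t$ be the generator and the semigroup. Coupling the two initial values at the origin gives
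$$\mathbb P(Z_t=y)=\langle\psi_0,P_t\psi_y\rangle=\langle\psi_{-y},P_t\psi_0\rangle .\tag{3.1}$$

Let $p_s$ and $p_a$ be the even and odd parts of $p$. Write a function as $g=g_\emptyset+g_x\psi_x+g_y\psi_y+g_{xy}\psi_x\psi_y$, with coefficients depending on the other sites. The pair $\{x,y\}$, with $z=y-x$, contributes to $\mathcal Lg$ the term
$$(g_y-g_x)\Big[p_s(z)(\psi_x-\psi_y)+(1-2q)p_a(z)(\psi_x+\psi_y)+2\sqrt{f(q)}\,p_a(z)(1-\psi_x\psi_y)\Big].$$
Sum over pairs and use $\sum_zp_a(z)=0$. On nonempty sets, the matrix $\langle\psi_A,\mathcal L\psi_{A'}\rangle$ is then $\mathsf S+\mathsf A$. Here $\mathsf S$ is the generator of the symmetric exclusion process with rates $p_s$, acting on finite sets. The matrix $\mathsf A$ is antisymmetric, and its only nonzero entries, together with their transposes, are
$$\begin{aligned}\mathsf A(A,(A\setminus\{x\})\cup\{y\})&=(1-2q)\,p_a(y-x),&&x\in A,\ y\notin A,\\ \mathsf A(A,A\setminus\{x\})&=-2\sqrt{f(q)}\sum_{y\in A}p_a(y-x),&&x\in A.\end{aligned}$$
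We call these transitions *hops* and *removals*. For a function $\zeta$ on nonempty finite sets, write
$$\|\zeta\|^2=\sum_A\zeta(A)^2,\qquad\mathcal E(\zeta)=\tfrac12\sum_{A\ne A'}\mathsf S(A,A')(\zeta(A)-\zeta(A'))^2 .$$

3.2. *Crowded sets.* Fix $e\in\{\pm e_1,\dots,\pm e_d\}$. Call $e\cdot x$ the height of $x$, and let $h(A)$ be the greatest height in $A$. Let $n(A)$ be the number of points of $A$ with height at least $h(A)-R$. Say that $A$ is *crowded* if $n(A)\ge2$.

LEMMA 3.1. *For every integer $k\ge1$,*
$$\sum_{A\ \mathrm{crowded}}\zeta(A)^2\le C\big(k^{-1}\|\zeta\|^2+k\,\mathcal E(\zeta)\big),\qquad\sum_An(A)\zeta(A)^2\le C\big(\|\zeta\|^2+\mathcal E(\zeta)\big).$$

PROOF. Choose $z$ with $p_s(z)>0$ and $e\cdot z\ge1$. For crowded $A$, choose a highest point $x$, and let $A_j$ be the set obtained by moving it to $x+jz$. Then
$$\zeta(A)^2\le\frac2k\sum_{j=1}^k\zeta(A_j)^2+2k\sum_{j=1}^k(\zeta(A_j)-\zeta(A_{j-1}))^2 .$$
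For $j\ge1$ the moved point is the unique highest point of $A_j$. Its height exceeds the next one by an amount between $j\,e\cdot z$ and $j\,e\cdot z+R$. So a given set equals $A_j$ for at most $R+1$ pairs $(A,j)$. Summing over $A$ proves the first bound.

For the second, consider the points $x$ counted by $n(A)$ such that $x+jz\notin A$ for all $j\ge1$. There are at least $n(A)/(R+1)$ of them. Move one of them by $R+1$ steps of $z$. It becomes the unique highest point, so the final set determines $(A,x)$. Each intermediate hop, together with its index, also determines $(A,x)$. Now sum
$$\zeta(A)^2\le2\zeta(A_{R+1})^2+C\sum_{j=1}^{R+1}(\zeta(A_j)-\zeta(A_{j-1}))^2$$
over the pairs $(A,x)$. □

PROOF OF PROPOSITION 2.1. For small $\theta>0$, let $\zeta_t(A)=\exp(\theta h(A))\langle\psi_A,P_t\psi_0\rangle$. By finite propagation, the coefficients of $P_t\psi_0$ and of $P_t\mathcal L\psi_0$ with $A\not\subset B_r$ have an $\ell^2$ norm that decays faster than any exponential in $r$. This justifies the following differentiation and rearrangement. With $\Delta=h(A)-h(A')$,
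$$\frac12\frac{d}{dt}\|\zeta\|^2=-\mathcal E(\zeta)+2\sum_{\Delta>0}\big[\mathsf S(A,A')(\cosh\theta\Delta-1)+\mathsf A(A,A')\sinh\theta\Delta\big]\zeta(A)\zeta(A').$$
In each nonzero term, $A$ has a unique highest point $x$, which either hops down or is removed. A removal requires another point of $A$ in $x+B_R$. Thus $\Delta\le R$, and each $A$ has a bounded number of partners $A'$.

For a hop, write $\zeta(A)\zeta(A')=\zeta(A)^2+\zeta(A)(\zeta(A')-\zeta(A))$. The second parts contribute at most $C\theta\|\zeta\|\mathcal E(\zeta)^{1/2}$ in total. If $A$ is not crowded, every hop $z$ with $e\cdot z<0$ is available and has $\Delta=-e\cdot z$. The coefficient of $\zeta(A)^2$ is then
$$-2\theta(1-2q)\sum_{e\cdot z<0}p_a(z)\,e\cdot z+O(\theta^2)=-\theta(1-2q)\,m\cdot e+O(\theta^2).$$
If $A$ is crowded, this coefficient is $O(\theta)$.

For a removal, $A$ is crowded, and a given $A'$ comes from at most $Cn(A')$ sets $A$. By Cauchy–Schwarz and Lemma 3.1, the removals and the errors from crowded sets add up to at most
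$$C\theta\big(k^{-1}\|\zeta\|^2+k\,\mathcal E(\zeta)\big)^{1/2}\big(\|\zeta\|^2+\mathcal E(\zeta)\big)^{1/2}.$$
Take $k=\lceil\theta^{-2/3}\rceil$. For small $\theta$, the sum of all the errors is at most $\mathcal E(\zeta)+C\theta^{4/3}\|\zeta\|^2$. Since $\|\zeta_0\|=1$, we obtain
$$\|\zeta_t\|\le\exp\{-\theta(1-2q)(m\cdot e)t+C\theta^{4/3}t\}.$$
By (3.1),
$$\mathbb P(Z_t=y)\le\exp\{\theta\,e\cdot(y-(1-2q)mt)+C\theta^{4/3}t\}.$$
If $|y-(1-2q)mt|\ge\varepsilon t$, a suitable $e$ and $\theta=c\varepsilon^3$ make this at most $\exp(-c\varepsilon^4t)$. Sum over $|y|\le Ct$ and use finite propagation for the remaining $y$. □

**4. Entropy production.** In this section we prove Proposition 2.2. We write $H(\cdot\mid\cdot)$ for relative entropy, and recall that $\mathsf d^2\le H$.

4.1. *Estimates in a box.* For a law $\mu$ on configurations, let $H_\ell$ be the relative entropy of its marginal on $B_\ell$ with respect to the symmetrization of that marginal. We use the logarithmic Sobolev inequality of Yau [20], whose constant does not depend on $\ell$ or on the number of particles. For a probability $\mu$ on $\{0,1\}^{B_\ell}$ it gives
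$$H_\ell\le C\ell^2\sum_{\{x,y\}}\mathsf d(\mu,\mu^{xy})^2 .\tag{4.1}$$
The sum is over the nearest-neighbor edges of $B_\ell$, and $\mu^{xy}$ is the image of $\mu$ under the exchange of $x$ and $y$.

LEMMA 4.1. *Suppose that $m\cdot v=1$, and let $j=\sum_zp(z)(z\cdot v)\,\eta(z)(1-\eta(0))$. For every law $\mu$, every $\alpha\in[0,1]$ and every $\ell_*=2^iR$,*
$$\mu\big[j-f(\alpha)-(1-2\alpha)(\eta(0)-\alpha)\big]\le C\ell_*^{-d}+C\sum_{\ell\in\{R,2R,4R,\dots,\ell_*\}}\ell^{-d}\big(H_\ell^{1/2}+H_\ell\big).$$

PROOF. Let $\bar\eta_\ell$ be the density in $B_\ell$. The average of $(\eta(x)-\alpha)(\eta(y)-\alpha)$ over distinct $x,y\in B_\ell$ is
$$Q_\ell=(\bar\eta_\ell-\alpha)^2-\frac{f(\bar\eta_\ell)}{|B_\ell|-1}.$$
After symmetrization on $B_R$, the left side of the lemma becomes $-\mu(Q_R)$. By Pinsker's inequality, the symmetrization changes it by at most $CH_R^{1/2}$.

Put $D=\bar\eta_\ell-\bar\eta_{2\ell}$. Then
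$$Q_\ell=Q_{2\ell}+2(\bar\eta_{2\ell}-\alpha)D+g,\qquad|g|\le D^2+C\ell^{-d}.$$
Consider the uniform law on $B_{2\ell}$ with a given number of particles. Under it, $D$ and $Q_\ell-Q_{2\ell}$ have mean zero, and hence so does $g$. Hoeffding's inequality for sampling without replacement [9] gives $\log E\,e^{\theta D}\le C\theta^2\ell^{-d}$ for all $\theta$. It follows that $\log E\exp(\theta\ell^dg)\le C\theta^2$ for $|\theta|\le c$. The entropy inequality, applied conditionally on the number of particles, now yields
$$\mu\big[\mu(D\mid\bar\eta_{2\ell})^2\big]\le C\ell^{-d}H_{2\ell},\qquad|\mu(g)|\le C\ell^{-d}\big(H_{2\ell}^{1/2}+H_{2\ell}\big).$$
Also $\mu[(\bar\eta_{2\ell}-\alpha)^2]\le\mu(Q_{2\ell})^++C\ell^{-d}$. By Cauchy–Schwarz,
$$2\big|\mu[(\bar\eta_{2\ell}-\alpha)D]\big|\le\mu(Q_{2\ell})^++C\ell^{-d}\big(H_{2\ell}^{1/2}+H_{2\ell}\big).$$
The negative parts of the expectations therefore satisfy
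$$\mu(Q_\ell)^-\le\mu(Q_{2\ell})^-+C\ell^{-d}\big(H_{2\ell}^{1/2}+H_{2\ell}\big).$$
Iterate, and use $Q_{\ell_*}\ge-C\ell_*^{-d}$. □

4.2. *Reduction to a finite system.* Fix $T$. Replace $\rho$ by $\max(\rho,T^{-d-3})$ and $\lambda$ by $\min(\lambda,1-T^{-d-3})$. By finite propagation, this changes the law of $\eta^s_t$ on $B_\ell$ by $O(T^{-3})$ in total variation, which does not affect (2.2)–(2.4). We may thus assume that the logits of $\lambda$ and $\rho$ are $O(\log T)$. The constants below depend on these densities only through a lower bound on $\sigma$.

Let $\alpha_*(r)=\mathbb P(r+\omega_0\le0)$, so that $\eta^s_0(x)$ has mean $\alpha_*(x\cdot v-s)$. This function equals $\lambda$ for $r<-C$ and $\rho$ for $r>0$.

Choose a sequence of primitive vectors $w=Nv'\in\mathbb Z^d$, with $N\to\infty$, $v'\to v$ and $m\cdot v'=m\cdot v$, such that $x\mapsto w\cdot x$ is injective on boxes whose size tends to infinity. This only requires choosing rational directions that avoid finitely many hyperplanes at each stage.

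For each $w$, consider the exclusion process on $\mathbb Z$ that jumps from $k$ to $k+w\cdot z$ at rate $p(z)$, started from the product measure with densities $\alpha_*(k/N)$. Take $k=\lfloor-sN\rfloor$. By finite propagation, the law of $(\eta_t(k+w\cdot x))_{x\in B_\ell}$ converges along the sequence to that of $\eta^s_t$ on $B_\ell$, for all but countably many $s$. By Fatou's lemma, it suffices to prove our bounds for this process, with $N^{-1}\sum_k$ in place of $\int ds$, uniformly in $w$.

We restrict the process to $[-n,n]$, treating each outside site as a reservoir of density $\lambda$ on the left and $\rho$ on the right. That is, we average the generator over independent Bernoulli variables at the outside sites. The bounds will be uniform in large $n$, and we let $n\to\infty$ first. Let $\mu_t$ be the law of this finite chain.

Let $\alpha(r,t)$, $t\le T$, be a Lipschitz profile that decreases from $\lambda$ to $\rho$ over a bounded interval of $r$, and let $\phi=\log(\alpha/(1-\alpha))$. Suppose that $|\partial_r\phi(\cdot,t)|\le\gamma_t\le1$. A subscript $k$ denotes evaluation at $r=k/N$. Let $\nu_t$ be the product measure with densities $\alpha_k$, and put
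$$F_t=d\mu_t/d\nu_t,\qquad\mathcal H_t=H(\mu_t\mid\nu_t).$$
Let $\Gamma_t$ be the $\nu_t$-expectation of the sum, over all transitions, of the rate times the squared increment of $\sqrt{F_t}$. The inequality $a\log(b/a)\le b-a-(\sqrt b-\sqrt a)^2$ gives
$$\mathcal H_t'\le-\Gamma_t+\mu_t\Big[V-\sum_k\partial_t\phi_k\,(\eta(k)-\alpha_k)\Big],\tag{4.2}$$
where $V$ is the $\nu_t$-adjoint of the generator applied to 1. Explicitly,
$$V=\sum_{k,z}p(z)\big(e^{\phi_k-\phi_{k+w\cdot z}}-1\big)\,\eta(k+w\cdot z)(1-\eta(k))-\sigma\,m\cdot w.\tag{4.3}$$
To see this, change variables in each exchange. Besides the sum displayed, one gets $\sum p(z)(\eta(k+w\cdot z)-\eta(k))$ over the pairs that meet $[-n,n]$. This telescopes to reservoir variables, and its mean is $-\sigma\,m\cdot w$.

Put $\mathcal D_t=\Gamma_t+N\gamma_t\log T$. Let $H_\ell(k)$ be the quantity $H_\ell$ for the law of $(\eta(k+w\cdot x))_{x\in B_\ell}$ under $\mu_t$. We claim that, for $\ell\le T$,
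$$\sum_{|k|\le n/2}H_\ell(k)\le C\ell^{d+2}\,\mathcal D_t.\tag{4.4}$$
Indeed, for $p(z)>0$ and $k'=k+w\cdot z$, the distance $\mathsf d(\mu_t,\mu_t^{kk'})^2$ is at most $C$ times the corresponding term of $\Gamma_t$, plus $C(\phi_k-\phi_{k'})^2$. The latter terms sum to at most $CN\gamma_t\log T$. A nearest-neighbor exchange in $\mathbb Z^d$ is a product of boundedly many exchanges along the support of $p$. The Hellinger distance is invariant under exchanges and decreases on taking marginals. So (4.4) follows from the triangle inequality and (4.1).

4.3. *Choice of the reference profile.* Write $\bar\alpha=(\lambda+\rho)/2$.

PROOF OF (2.2). Take $\alpha$ independent of $t$, with $\alpha(0)=\bar\alpha$ and $\partial_r\phi=-1$ wherever $\rho<\alpha<\lambda$. Let $\gamma_t=1$. Then $\mathcal H_0\le CN\log^2T$ and $|V|\le CN\log T$. By (4.2), $\int_0^T\mathcal D_t\,dt\le CNT\log T$. Now apply (4.4). □

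PROOFS OF (2.3) AND (2.4). Here $m\cdot w=N$. For $\rho\le\alpha\le\lambda$, define $\alpha(r,t)$ by
$$r=(1-2\alpha)t+r_0(\alpha),\qquad r_0(\alpha)=-T^{1/3}\int_{\bar\alpha}^\alpha\frac{dq}{f(q)^2},$$
and extend it by the constants $\lambda$ and $\rho$. Then $\partial_t\phi+(1-2\alpha)\partial_r\phi=0$. In the nonconstant region,
$$a:=-\partial_r\phi=\frac1{2tf(\alpha)+T^{1/3}/f(\alpha)}\le\gamma_t:=T^{-1/6}(t+T^{1/3})^{-1/2}.$$
Note that $\gamma_t\le T^{-1/3}$ and $\int_0^T\gamma_t\,dt\le CT^{1/3}$.

As functions of $r$, both $a$ and $af(\alpha)=-\partial_r\alpha$ have a bounded number of intervals of monotonicity. Their total variation is thus $O(\gamma_t)$, and
$$\sum_ka_k\le CN\log T,\qquad\sum_ka_k^2\le CN\gamma_t\log T,\qquad\sum_ka_kf(\alpha_k)=N\sigma+O(\gamma_t).$$
Expand the exponential in (4.3). The quantity in brackets in (4.2) becomes
$$\sum_ka_k\big[j_k-f(\alpha_k)-(1-2\alpha_k)(\eta(k)-\alpha_k)\big]+O(N\gamma_t\log T),$$
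where $j_k$ is the function $j$ of Lemma 4.1, formed with $v'$ and centered at $k$.

Apply that lemma at each $k$, and then use (4.4) and Cauchy–Schwarz. Since $d\ge2$, the scale $\ell$ contributes at most
$$C(N\gamma_t\log T)^{1/2}\,\mathcal D_t^{1/2}+C\gamma_t\ell^2\,\mathcal D_t .$$
Take $\ell_*$ comparable to a small multiple of $\gamma_t^{-1/2}$. The second terms then sum to at most $\mathcal D_t/4$. There are $O(\log T)$ scales, and $\ell_*^{-d}\le C\gamma_t$. Hence
$$\mathcal H_t'\le-\tfrac12\mathcal D_t+CN\gamma_t\log^3T .$$

Next we bound $\mathcal H_0$. A site with $r>0$ contributes at most $(\alpha-\rho)/(1-\alpha)\le C\alpha$. At time 0 we have $|dr|=T^{1/3}f(\alpha)^{-2}|d\alpha|$, so these sites contribute at most $CNT^{1/3}\log T$ in total. The sites with $r<-C$ are treated symmetrically, and the remaining ones contribute $O(N)$. Therefore
$$\sup_{t\le T}\mathcal H_t+\int_0^T\mathcal D_t\,dt\le CNT^{1/3}\log^3T.\tag{4.5}$$
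Together with (4.4), this proves (2.3).

Since $\nu_t$ is a product measure, the relative entropies of the marginals on the sets $k+w\cdot B_\ell$ sum to at most $|B_\ell|\mathcal H_t$, by Shearer's inequality. Let $\bar\eta_k$ and $\bar\alpha_k$ be the averages of $\eta$ and $\alpha$ over such a set. The entropy inequality and Hoeffding's inequality give
$$\frac1N\sum_{|k|\le 2MTN}\mu_t\big[(\bar\eta_k-\bar\alpha_k)^2\big]\le CT\ell^{-d}+CT^{1/3}\log^3T\le CT\ell^{-2}.$$
By monotonicity, $N^{-1}\sum_k|\bar\alpha_k-\alpha_k|\le C\ell$. Finally,
$$\int|\alpha(r,t)-u(r/t)|\,dr=\int_\rho^\lambda|r_0(\alpha)|\,d\alpha\le CT^{1/3}\log T.$$
These three bounds and Cauchy–Schwarz give (2.4). □

**5. Proofs of the laws of large numbers.** For Theorem 1 we may normalize $v$ to lie in the hyperplane $\Pi=\{m\cdot v=1\}$. In Case A we write $\langle\cdot\rangle$ for the integral over $v$ in an arbitrary fixed compact subset of $\Pi$. In Case B it denotes the value at $v=e_1/m_1$.

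5.1. *Differentiating the current.* This subsection concerns Case A. Let $\tilde L_t(x)$ be $L_t(x)$ truncated to $[-MT,MT]$. The current integrated over levels is
$$J(t,v)=\int_{-MT}^{MT}\sum_zp(z)\,z\;\mathbb E\big[\eta^s_t(0)(1-\eta^s_t(z))\big]ds=\sum_zp(z)\,z\;\mathbb E\big(\tilde L_t(z)-\tilde L_t(0)\big)^+ .$$
Let $o_t(x)$ be the starting site of the particle at $x$ if its label is finite, and let $o_t(x)=0$ otherwise. We write $\partial_n$ for the one-sided derivative in $v$ in the direction $n$.

LEMMA 5.1. *The function $J(t,\cdot)$ is Lipschitz. For generic $v$, bounded $n\in\mathbb R^d$ and $t\le T$,*
$$\sigma\,\frac d{dt}\mathbb E^0(n\cdot X_t)^2=2\,n\cdot\partial_nJ(t,v)+O(1).\tag{5.1}$$

PROOF. The tagged particle jumps by $z$ at rate $p(z)$ if the label at $X_t+z$ exceeds its own. It jumps by $-z$ at rate $p(z)$ if the label at $X_t-z$ is smaller than its own. A particle at $x$ with finite label has displacement $x-o_t(x)$. By mass transport, the left side of (5.1) therefore equals
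$$2\sum_zp(z)(n\cdot z)\,\mathbb E\Big[\mathbf 1\{L_t(0)<L_t(z)\}\;n\cdot\big(o_t(z)-o_t(0)\big)\Big]+O(1).$$

For fixed clocks and marks, $L_t(x)$ is obtained from finitely many initial labels by taking maxima and minima. So $\tilde L_t(x)$ is continuous and piecewise affine in $v$. Its Lipschitz constant is integrable, by finite propagation. At a generic $v$ its gradient is $o_t(x)$, unless the label is finite with modulus at least $MT$, which is a negligible event. Differentiating the second formula for $J$ gives (5.1). □

Let $x^\perp$ be the orthogonal projection of $x$ on $m^\perp$.

COROLLARY 5.1. *For $t\le T$, we have $\big\langle\mathbb E^0|X_t^\perp|^2\big\rangle\le CT^{7/6}\log^2T$.*

PROOF. Let $n\perp m$. The function $\sum_zp(z)(n\cdot z)\eta(0)(1-\eta(z))$ has mean zero under every exchangeable law on $B_R$. Hence $|n\cdot J|\le C\int_{-MT}^{MT}\epsilon_R(s,t)^{1/2}ds$. By (2.3) and Cauchy–Schwarz,
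$$\int_0^T|n\cdot J|\,dt\le CT^{7/6}\log^2T\qquad\text{for }v\in\Pi.$$
The vector $n$ is parallel to $\Pi$, and almost every point of $\Pi$ is generic. Multiply (5.1) by a smooth nonnegative cutoff on $\Pi$, integrate by parts in $v$, and integrate in time. Then sum over an orthonormal basis of $m^\perp$. □

5.2. *Nearly equal labels.* In this subsection and the next, set
$$\tau=T^{1/(100d)},\qquad\ell=\lceil8K\tau\rceil,\qquad\delta=T^{-5/8}.$$
Let $G_t$ be the event that $L_t(0)$ is finite and that some other label in $B_\ell$ lies within $\delta$ of it. The following lemma is the only place where the rank of $p$ matters.

LEMMA 5.2. *In the settings of Theorems 1 and 3, $\langle\mathbb P(G_t)\rangle\le CT^{-1/100}$ for all $t\le T$.*

PROOF. Call $a\in\mathbb Z^d\setminus\{0\}$ a *companion* if $|L_0(a)-L_0(0)|\le\delta$ and the particle started at $a$ is in $X_t+B_\ell$ at time $t$. By mass transport, $\mathbb P(G_t)=\sigma\,\mathbb P^0(\text{there is a companion})$.

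Let $r=2$ in Case A and $r=1$ in Case B. Choose a surjective homomorphism $\pi:\mathbb Z^d\to\mathbb Z^{d-r}$ whose kernel contains every $z$ with $p(z)\ne p(-z)$. We first show that there is $g_t\ge0$, independent of $v$, with $\sum_yg_t(y)\le C\ell^d$ and
$$\mathbb P^0(a\text{ is a companion}\mid\omega)\le g_t(\pi a)\,\mathbf 1\{|L_0(a)-L_0(0)|\le\delta\}.\tag{5.2}$$

If $d=r$, take $g_t=1$. Otherwise we adapt Liggett's comparison with independent walks [12, Chapter VIII, Section 1]. Let $g_0$ be a constant multiple of a product of triangular functions, chosen positive definite, at least 1 on $\pi B_\ell$, and with sum at most $C\ell^d$. Let $g_t$ be its evolution under the symmetric walk that jumps by $\pi z$ at rate $2p(z)$. Then $g_t$ is even and positive definite, so it is maximal at 0.

A particle with finite label makes each jump $z$ with $\pi z\ne0$ at rate $p(z)$, whatever the other labels are. Consider two such particles, at $x$ and $y$. The generator applied to $g_t(\pi(y-x))$ is the same as for independent walks, except that their jumps onto each other are replaced by an exchange. With $z=y-x$, the correction is
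$$-2p(z)\big(g_t(0)-g_t(\pi z)\big)\le0.$$
So, along their trajectories $x_{t'},y_{t'}$, the process $g_{t-t'}(\pi(y_{t'}-x_{t'}))$, $t'\le t$, is a supermartingale. This proves (5.2).

In Case B, the values of $a\cdot v$ along a fiber of $\pi$ form an arithmetic progression. The sum of $\mathbb P^0(|L_0(a)-L_0(0)|\le\delta)$ over the nonzero $a$ in the fiber is thus at most $C\delta$. So $\mathbb P(G_t)\le C\ell^d\delta$, which suffices.

In Case A, first consider companions with $|a^\perp|>3T^{3/5}$. If there is one, some particle with finite label in $X_t+B_\ell$ has transversal displacement greater than $T^{3/5}$. By mass transport and Corollary 5.1, the probability of this, integrated over $v$, is at most
$$C\ell^d\,T^{7/6-6/5}\log^2T\le CT^{-1/100}.$$

Now consider $|a^\perp|\le3T^{3/5}$. If $a\ne0$ and $|a\cdot v|\le\delta$ for some $v$ in our compact subset of $\Pi$, then $|a|\le C|a^\perp|$ for large $T$. The set of such $v$ therefore has measure at most $C\delta/|a|$. Each fiber of $\pi$ is a coset of a lattice of rank 2. By (5.2), these companions contribute at most
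$$C\delta\sum_{0<|a|\le CT^{3/5}}\frac{g_t(\pi a)}{|a|}\le C\delta\,\ell^d\,T^{3/5}\le CT^{-1/100}.\qquad\square$$

5.3. *The rarefaction fan.*

PROOFS OF THEOREMS 1 AND 3. For $\xi\in\{0,1\}^{B_\ell}$ with density $\bar\xi$, let
$$b(\xi)=\sup\mathbb P\big(|Z_\tau-(1-2\bar\xi)m\tau|>\tau^{4/5}\big).$$
Here $Z$ is a second-class particle started at the origin, and the supremum is over the configurations that agree with $\xi$ on $B_\ell\setminus\{0\}$. By finite propagation, the choice of the configuration outside $B_\ell$ changes the probability by at most $Ce^{-c\tau}$.

The uniform law with $k$ particles in $B_\ell$ is bounded by $|B_\ell|+1$ times the Bernoulli law of density $k/|B_\ell|$. By Proposition 2.1, the mean of $b$ under any exchangeable law is therefore at most $C\exp(-c\tau^{1/5})$. Since $\mu\le2\mu^{\rm sym}+2(\sqrt\mu-\sqrt{\mu^{\rm sym}})^2$,
$$\mathbb E\,b(\eta^s_t)\le2\epsilon_\ell(s,t)+C\exp(-c\tau^{1/5}).\tag{5.3}$$

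We transfer this bound to the random level $S=L_t(0)$. If $S$ is finite and $G_t$ does not occur, then $\eta_t^s=\eta_t^S$ on $B_\ell$ for every $s\in[S,S+\delta]$. Hence
$$\mathbb E\big[b(\eta^S_t);\,S\text{ finite}\big]\le\mathbb P(G_t)+Ce^{-T}+\delta^{-1}\int_{-MT}^{MT}\mathbb E\,b(\eta^s_t)\,ds .$$
We have $\delta^{-1}\ell^{d+2}T^{-2/3}\log^3T\le CT^{-1/100}$. So (5.3), (2.3) and Lemma 5.2 give
$$\Big\langle\int_{T/2}^T\mathbb E\big[b(\eta^S_t);\,S\text{ finite}\big]dt\Big\rangle\le CT^{1-1/100}.\tag{5.4}$$

Next we identify the density at level $S$. Let $T/2\le t\le T$. The function $s\mapsto q_\ell(s,t)$ is nondecreasing, and $s\mapsto u(-s/t)$ has Lipschitz constant $1/(2t)$. If they differ by $\varepsilon$ at one point, they differ by at least $\varepsilon/2$ on an adjacent interval of length $\varepsilon t$. By (2.4),
$$\mathbb E\sup_{|s|\le(M-1)T}|q_\ell(s,t)-u(-s/t)|\le C\ell^{-1/2}.\tag{5.5}$$

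Put $U_t=X_t\cdot v/t$. Under mass transport, $S$ corresponds to $\omega_0-tU_t$. In particular,
$$\mathbb E\,\eta^s_t(x)=\rho+\sigma\,\mathbb P^0(tU_t-\omega_0\ge x\cdot v-s).$$
On the other hand, $u(r)=\rho+\sigma P(U'\ge r)$, where $U'$ is uniform on $I$. Average over $x\in B_\ell$ and apply (2.4). Shifting a distribution function by $O(\ell)$ changes it by $O(\ell)$ in $L^1$, and $\ell^2\le T$. We get
$$\int_{\mathbb R}\big|\mathbb P^0(U_t\ge r)-P(U'\ge r)\big|\,dr\le C/\ell.\tag{5.6}$$
Since $1-2u(r)$ is the point of $I$ nearest to $r$, this implies $\mathbb E^0|1-2u(U_t)-U_t|\le C/\ell$.

Let $q^*_t$ be the fraction of the labels in $X_t+B_\ell$ that do not exceed the label of the tagged particle. The last bound and (5.5) show that
$$\mathbb E^0|1-2q_t^*-U_t|\le C\ell^{-1/2}.$$
By the Markov property and mass transport, (5.4) controls the probability that $X_{t+\tau}-X_t$ differs from $(1-2q_t^*)m\tau$ by more than $\tau^{4/5}$. The number of jumps of $X$ is dominated by a Poisson process of rate 2, so we can use Cauchy–Schwarz on that event. As $\tau^{-1/5}=T^{-2\kappa}$, we conclude that
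$$\Big\langle\mathbb E^0\int_{T/2}^T\Big|\frac{X_{t+\tau}-X_t}{\tau}-U_tm\Big|\,dt\Big\rangle\le CT^{1-2\kappa}.\tag{5.7}$$

Now let $T$ run over the powers of 2, and apply Markov's inequality and Borel–Cantelli. Almost surely, and for almost every $v$ in Case A, the time integral in (5.7) is at most $T^{1-\kappa}$ for all large $T$. Also, for all large $T$, the particle moves by at most $C\tau$ during every subinterval of $[0,2T]$ of length $\tau$. Consequently
$$\sup_{T/2\le t\le T}\Big|X_t-X_{T/2}-m\int_{T/2}^tU_{t'}\,dt'\Big|\le CT^{1-\kappa}.$$
Summing over dyadic scales gives
$$X_t=mY_t+O(t^{1-\kappa}),\qquad Y_t:=\int_1^tU_{t'}\,dt'.$$
Take the scalar product with $v$ to get $tU_t=Y_t+O(t^{1-\kappa})$. Then
$$\frac d{dt}\frac{Y_t}t=\frac{tU_t-Y_t}{t^2}=O(t^{-1-\kappa}).$$
So $Y_t/t=U+O(t^{-\kappa})$ for some random variable $U$, which proves (2.1). By (5.6), $U$ is uniform on $I$. In Case B, conditioning on $\omega_0$ gives the statement for almost every $\beta$. □

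5.4. *The shock.*

PROOF OF THEOREM 2. We are in Case A, with $v$ generic and in a compact subset of $\{m\cdot v<0\}$. Put $c_*=1-\lambda-\rho$. The mean current of the particles with finite label is the difference of two Bernoulli currents, namely $(f(\lambda)-f(\rho))m=\sigma c_*m$. Hence
$$\mathbb E^0X_t=c_*mt,\qquad\mathbb E\,o_t(0)=-\sigma c_*mt.$$
Define
$$\hat J=J-m\int_{-MT}^{MT}\big(c_*\,\mathbb E\,\eta_t^s(0)+\lambda\rho\big)\,ds.$$
Since $\int_{-MT}^{MT}\eta^s_t(0)\,ds=MT-\tilde L_t(0)$, Lemma 5.1 becomes
$$\sigma\frac d{dt}\operatorname{Var}^0(n\cdot X_t)=2\,n\cdot\partial_n\hat J+O(1).\tag{5.8}$$

Separate the finite and infinite labels in $\hat J$. The terms proportional to $MT$ add up to
$$MT\,m\,\big[f(\lambda)+f(\rho)-c_*(\lambda+\rho)-2\lambda\rho\big]=0.$$
Apart from a negligible truncation error, what remains is
$$\sum_zp(z)\,z\,\mathbb E\big[\mathbf 1\{L_t(0)<L_t(z)\}\;v\cdot(o_t(z)-o_t(0))\big]+c_*m\,\mathbb E[v\cdot o_t(0)].$$
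By the proof of Lemma 5.1, this is also $\partial_n\hat J$ at $n=v$, up to $O(1)$. Take $n=v$ in (5.8). Since variances are nonnegative,
$$\int_0^Tv\cdot\hat J\,dt\ge-CT.\tag{5.9}$$

Now take $\ell=\lfloor T^{1/(d+4)}\rfloor$, and set
$$W(t)=\int_{-MT}^{MT}\mathbb E\big[(\lambda-q_\ell(s,t))(q_\ell(s,t)-\rho)\big]\,ds.$$
Symmetrize on $B_\ell$ and use the identity $f(q)-c_*q-\lambda\rho=(\lambda-q)(q-\rho)$. With (2.2), this gives
$$\int_0^T|\hat J-mW|\,dt\le C\int_0^T\!\!\int_{-MT}^{MT}\big(\epsilon_\ell^{1/2}+\ell^{-d}\big)\,ds\,dt\le CT^2\ell^{-1}\log T.$$
Because $m\cdot v<0$, it follows from (5.9) that $\int_0^TW\,dt\le CT^2\ell^{-1}\log T$. On the other hand, $q_\ell$ lies between the empirical densities of Bernoulli fields of densities $\rho$ and $\lambda$, so $W\ge-CT/\ell$. Therefore
$$\int_0^T|\hat J|\,dt\le CT^2\ell^{-1}\log T.$$

Integrate (5.8) in time and against a smooth cutoff $\vartheta\ge0$ supported in $\{m\cdot v<0\}$. Integrating by parts in $v$ and summing over the coordinate directions $n$, we obtain
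$$\int\vartheta(v)\;\mathbb E^0\Big|\frac{X_T}T-c_*m\Big|^2dv\le CT^{-1/(d+5)}.$$
This is summable along $T_k=k^{2(d+5)}$. So, for almost every $v$, we have $X_{T_k}/T_k\to c_*m$ a.s. Since $T_{k+1}/T_k\to1$ and the number of jumps of $X$ is dominated by a Poisson process, the convergence holds along all times. □
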